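\documentclass[letterpaper,USenglish,autoref]{lipics-v2021}

\usepackage{amssymb}

\title{Substructural Lower Bounds: Neither Laziness nor Bounded Aliasing Can Replace Shared Mutation}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Substructural Lower Bounds}
\authorrunning{Claude}
\Copyright{Claude}

\newcommand{\ms}[1]{\mathsf{#1}}
\newcommand{\mb}[1]{\mathbf{#1}}
\newcommand{\cell}{\ms{cell}}
\newcommand{\fields}{\ms{fields}}

\begin{document}
\nolinenumbers
\maketitle

\begin{abstract}
  Lazy functional languages allow a heap cell to be shared freely but updated
  only once.  Linear disciplines and Kolmogorov--Uspensky machines allow it to
  be updated freely but limit its sharing.  We prove that these mechanisms,
  even in combination, are asymptotically weaker than shared mutation.  The
  proof indexes a unary predicate on heaps by the free monoid over the writes
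  of an execution and counts the words that can occur.  We apply it to an
  on-line problem that an imperative pointer program solves in constant time
  per command.  With polymorphic data, every restricted program needs
  $\Omega(n\log n)$ steps for $n$ commands, which is tight.  With Boolean data
  it needs $\Omega(n\sqrt{\log n/\log\log n})$ steps.  This extends Pippenger's
  separation of pure from impure Lisp to lazy evaluation and to finite
  alphabets.  It also shows that Kolmogorov--Uspensky machines cannot simulate
  Sch\"onhage's storage modification machines in real time.
\end{abstract}

\section{Introduction}

Sharing and in-place update are the two basic economies of programming with
pointers.  Many models of computation offer one by restricting the other.  This
paper shows that the restriction has an asymptotic price.

Purely functional programs share without limit and never update.
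Pippenger~\cite{Pippenger97} gave a problem that takes linear time in Lisp with
mutation and $\Omega(n\log n)$ time without it.  His problem is \emph{on-line}:
each response is due before the next input is read.  It is also
\emph{symbolic}: its data are atoms, which a program can move but cannot encode.
Bird, Jones, and de Moor~\cite{Bird97} then solved the same problem in linear
time in a lazy language, where a suspension is overwritten by its value.  Two
questions remained.  Can lazy evaluation always match mutation?  Does any
separation survive, even for eager evaluation, when the data are bits?

The opposite restriction is older.  The machines of Kolmogorov and
Uspensky~\cite{KU58} freely rewrite a graph of bounded degree.  Sch\"onhage's
storage modification machines~\cite{Schoenhage80} drop the bound on incoming
edges, and they simulate Kolmogorov--Uspensky machines in real time.  Whether
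the converse holds is a question that goes back to Sch\"onhage's paper; see also
Gurevich's survey~\cite{Gurevich88}.  To our knowledge, none of these three
questions has been answered.

We answer all three, stating our proofs with a predicate like that of Aberl\'e, Martens, and
Pfenning~\cite{AMP25}.  They index a unary logical predicate by a monoid of
resources and assign the unit to unrestricted values.  Choosing a free monoid
then reveals where each part of a result came from, whatever the program.  We
take one generator for each \emph{write} to the heap, so that a word records the
writes through which a value is obtained.  The fundamental theorem says that a
fast computation depends only on short words starting at a few cells.  A
substructural discipline makes short words scarce.  We turn these two facts into
lower bounds with counting and encoding methods from the theory of data
structures~\cite{Chazelle90,Fredman89,Larsen12}.

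Our bounds concern total running time, so amortization does not evade them.
Like Pippenger's, they apply to deterministic on-line programs whose cells have
bounded size.  We make no claim about off-line computation or about languages
with constant-time arrays.

\section{A Minimal Machine}
\label{sec:machine}

We use one machine model for all the languages under consideration.  A machine
has $g$ registers, a heap of cells with $f\geq 2$ fields each, and a finite
program.  A \emph{value} is an address, an atom, or one of finitely many
constants $c$, which include $0$ and $1$.
\[
  \begin{array}{llcll}
    \mbox{Instructions} & I & ::= & x := c \mid x := y \mid \mb{if}\; x = y\; \mb{goto}\; l \\
    & & \mid & x := y.i & (\mbox{load}) \\
    & & \mid & x := \mb{new}(y_1,\ldots,y_f) \mid \mb{set}\; x\; (y_1,\ldots,y_f) & (\mbox{write}) \\
    & & \mid & \mb{read}\; x\; y \mid \mb{print}\; x
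  \end{array}
\]
The instruction $\mb{new}$ allocates the next unused address, a natural number,
and $\mb{set}$ overwrites the cell whose address is in $x$.  An input symbol
consists of a constant naming a command and a datum, and $\mb{read}$ places them
in two registers.  Atoms enter only as data.  A \emph{configuration} consists of
the program counter, the registers, the next unused address, and the heap.
Execution starts with an empty heap and constants in the registers.  Time $t$ is
the moment just after step $t$.  Logarithms are binary, and constants in
asymptotic bounds may depend on the machine.

Our lower bounds are for a single task, the \emph{graph problem}.  Its input
manipulates an abstract graph in which every node has a datum and two outgoing
edges, numbered $0$ and $1$.  There are three cursors, initially on the only
node.  Each node starts with datum $0$ and both edges pointing to itself.
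\begin{center}
  \begin{tabular}{lll}
    Command & Effect & Response \\\hline
    $\ms{fresh}(p)$ & move cursor $p$ to a new node & $0$ \\
    $\ms{copy}(p,p')$ & move $p$ to the node at $p'$ & $0$ \\
    $\ms{follow}(p,i)$ & move $p$ along edge $i$ & $0$ \\
    $\ms{link}(p,i,p')$ & redirect edge $i$ of the node at $p$ to the node at $p'$ & $0$ \\
    $\ms{put}(p,a)$ & set the datum at $p$ to $a$ & $0$ \\
    $\ms{get}(p)$ & none & the datum at $p$
  \end{tabular}
\end{center}
In the \emph{polymorphic} version each $a$ is an atom.  In the \emph{Boolean}
version it is $0$ or $1$, so the input alphabet is finite.  A machine
\emph{solves} the problem if, on every input, it alternately reads a command and
prints the response.  The \emph{cost} of a block of commands is the number of
steps from the preceding response to the last response of the block.  A machine
\emph{needs} $T(n)$ steps if, for all large $n$, some input of length $n$ costs
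at least $T(n)$.

\begin{theorem}
  \label{thm:upper}
  Both versions can be solved in $O(1)$ steps per command.  Without $\mb{set}$,
  both can be solved in $O(n\log n)$ steps for $n$ commands.
\end{theorem}
\begin{proof}
  For the first claim, use a cell for each node and a register for each cursor.
  For the second, name the nodes by binary numerals, stored as lists.  Keep a
  binary trie that maps each name to a datum and two names.  A command searches
  or rebuilds a bounded number of paths of length $O(\log n)$.
\end{proof}

An input can set up any graph on $V$ nodes with $O(V\log V)$ commands.  It first
builds a balanced binary tree with $V$ leaves, keeping one cursor at the root.
The leaves are the nodes of the graph, and each edge is set by walking the other
two cursors to its endpoints.  Finally, the first cursor moves to a chosen
\emph{entry node}.  Our hard inputs begin with such a prologue and leave the
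first cursor at the entry node afterwards.

\section{A Predicate Indexed by Writes}
\label{sec:predicate}

Fix a run of a machine.  A \emph{write} is a step that executes $\mb{new}$ or
$\mb{set}$, and we identify it with its step number $e$.  Let $\cell(e)$ be the
address written and $\fields(e)$ the set of values stored.  The write $e$ is
\emph{current} at time $t$ if it is the last write to $\cell(e)$ up to that
time.

Our resources $m$ are the elements of the free monoid generated by the writes,
with unit $\epsilon$ and length $|m|$.  The judgment $m\Vdash_t v\in[z]$ says
that, at time $t$, the value $v$ is obtained from the value $z$ by using exactly
the writes in $m$, in order.
\[
  \begin{array}{lcl}
    \epsilon \Vdash_t v\in[z] & \Longleftrightarrow & v = z \\[0.5ex]
    e\cdot m \Vdash_t v\in[z] & \Longleftrightarrow
      & \mbox{$e$ is current at $t$} \land \cell(e) = z
        \land \exists z'\in\fields(e).\; m\Vdash_t v\in[z']
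  \end{array}
\]
A product of resources splits just as it does for the ordered pairs
of~\cite{AMP25}.

\begin{lemma}[Composition]
  \label{lm:comp}
  $m_1\cdot m_2\Vdash_t v\in[z]$ iff there is a value $u$ with
  $m_1\Vdash_t u\in[z]$ and $m_2\Vdash_t v\in[u]$.
\end{lemma}
\begin{proof}
  By induction on $m_1$.
\end{proof}

For an address $z$ allocated by time $t$ and a radius $r\geq1$, the
\emph{$r$-view} of $z$ is
\[
  V^r_t(z) = \{\, m \mid 1\leq |m|\leq r \mbox{ and } m\Vdash_t v\in[z] \mbox{ for some } v \,\}.
\]
A view is nonempty and closed under nonempty prefixes.  It has at most $f^{k-1}$
words of length $k$.  Hence at most $(2f)^r$ writes occur in it, and together
they store at most $(2f)^r$ values.  The \emph{date} of a view is the latest
write that occurs in it.

For example, suppose write $1$ stores an atom $a$ in cell $u$, write $2$ stores
$u$ in cell $z$, and write $3$ replaces $a$ by $b$, with constants in all other
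fields.  Then $2\cdot1\Vdash_2 a\in[z]$ and $2\cdot3\Vdash_3 b\in[z]$.  The
$2$-view of $z$ at time $3$ has date $3$, although $z$ itself was not
overwritten.

\begin{lemma}[Dating]
  \label{lm:date}
  If $V^r_t(z)$ has date $e$, then $V^r_t(z) = V^r_e(z)$.
\end{lemma}
\begin{proof}
  Every write occurring in $V^r_t(z)$ is at most $e$ and is current at
  $t\geq e$, so it is current at $e$.  A cell has only one current write at any
  time.  By induction on $k\leq r$, the two views therefore have the same words
  of length $k$.
\end{proof}

\section{The Fundamental Theorem}
\label{sec:fundamental}

A machine cannot forge an address or an atom.  This plays the part of
polymorphism and lets us constrain every program at once.

Fix a time $t$ in a run.  A \emph{continuation} is a finite execution from the
configuration at time $t$, on any further input that contains no atoms.  It need
not agree with the rest of the run.  A value is \emph{old} if it is an atom or
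an address allocated by time $t$.  An old value is \emph{exposed} once it has
been in a register during the continuation, including at its start.  The
predicate $\Vdash_t$ always refers to the original run.

\begin{theorem}[Fundamental Theorem]
  \label{thm:ft}
  Each step of a continuation exposes at most one further value $v$, and in that
  case $e\Vdash_t v\in[u]$ for a single write $e$ and a previously exposed
  address $u$.  Moreover, the continuation executes the same instructions and
  prints the same values if we change the contents, at time $t$, of any cells
  whose addresses it never exposes.
\end{theorem}
\begin{proof}
  By induction on the number of steps, maintaining that every old value stored
  by a write of the continuation is exposed.
  \begin{description}
  \item[Case:] $x := y.i$, where $y$ holds the address $u$.  If the continuation
    has written $u$, then the loaded value is either not old or already exposed.
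    Otherwise $u$ is old, because allocation is a write, and it is exposed,
    because it is in a register.  The loaded value $v$ lies in $\fields(e)$ for
    the write $e$ to $u$ that is current at $t$.  Thus $e\Vdash_t v\in[u]$.
  \item[Case:] $\mb{new}$ or $\mb{set}$.  The stored values come from registers,
    so the old ones are exposed.  A newly allocated address is not old.
  \item[Case:] Any other instruction.  The heap is not consulted, and registers
    receive only constants or values from other registers.
  \end{description}
  Only the first case consults the heap of time $t$, and it does so at an
  exposed address.  This proves the second claim.
\end{proof}

The next lemma groups the exposed values around a few centers.  The same centers
serve every short extension of the continuation, which will matter for Boolean
data.

\begin{lemma}[Covering]
  \label{lm:cover}
  For a continuation of at most $\tau$ steps and an integer $\rho\geq1$, there
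  is a set $Z$ of at most $g+\tau/\rho$ old values with the following
  properties.
  \begin{enumerate}
  \item Every exposed $v$ satisfies $m\Vdash_t v\in[z]$ for some $z\in Z$ and
    $|m|<\rho$.
  \item In any extension of the continuation by at most $\rho$ steps, every
    exposed $v$ satisfies $m\Vdash_t v\in[z]$ for some $z\in Z$ and $|m|<2\rho$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  By \autoref{thm:ft}, the exposed values form a forest with at most $g$ roots
  and at most $\tau$ other nodes, whose edges are labeled by writes.  For some
  $a\in\{1,\ldots,\rho\}$, at most $\tau/\rho$ of the other nodes have depth
  congruent to $a$ modulo $\rho$.  Let $Z$ consist of these nodes and the roots.
  Every node lies fewer than $\rho$ edges below a member of $Z$, so
  Lemma~\ref{lm:comp} gives the first claim.  By \autoref{thm:ft}, each further
  step lengthens the words needed by at most one, which gives the second.
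\end{proof}

\section{Linear and Unrestricted Cells}
\label{sec:modes}

So far the machine was arbitrary, and a run can have many views.  If $n$ cells
point to one cell that is then overwritten $n$ times, a run of length $O(n)$ has
at least $n^2$ different $2$-views.  We now exclude this pattern.

\begin{definition}
  \label{def:sub}
  A machine is \emph{substructural} if there is a constant $d\geq1$ such that,
  in every run, the cells can be divided into \emph{linear} and
  \emph{unrestricted} ones subject to these conditions.
  \begin{enumerate}
  \item At any time, at most $d$ cells hold the address of a given linear cell.
  \item An unrestricted cell is written at most $d$ times.
  \item A write to an unrestricted cell never stores the address of a linear
    cell.
  \end{enumerate}
\end{definition}

Linear cells may be overwritten any number of times, and unrestricted cells may
have any number of references.  Cycles are allowed in both.  The third condition
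is the usual rule that unrestricted values own no linear
resources~\cite{Benton94,AMP25}.  Without it, an immutable forwarding cell in
front of each mutable cell would restore shared mutation.  Here are the intended
examples, to which we return in \autoref{sec:languages}.
\begin{center}
  \begin{tabular}{lll}
    Discipline & Linear cells & Unrestricted cells \\\hline
    eager and pure & none & data, closures, frames \\
    lazy and pure & none & these and suspensions \\
    linear types with in-place update & uniquely owned cells & shared data \\
    Kolmogorov--Uspensky & all vertices & none
  \end{tabular}
\end{center}
For a substructural machine we put $\kappa = 2fd$.

\begin{theorem}[Counting Views]
  \label{thm:count}
  In a run of $S$ steps of a substructural machine, at most $S\kappa^r$ distinct
  $r$-views occur, over all addresses and all times.
\end{theorem}
\begin{proof}
  We first count the words $e_1\cdots e_k$ that belong to some view.  In such a
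  word, $\cell(e_{i+1})\in\fields(e_i)$ for $i<k$, and all letters are current at
  a common time.  By the third condition, the writes to linear cells form a
  prefix.  Let $a$ be the length of that prefix, or $1$ if it is empty, and let
  $e_b$ be the latest of $e_1,\ldots,e_a$.  Then $e_1,\ldots,e_a$ are all
  current at time $e_b$.

  There are $k(k+1)/2\leq2^k$ choices for $(a,b)$ and at most $S$ for $e_b$.  We
  choose the other letters moving outward from position $b$.
  \begin{itemize}
  \item For $i<b$, the write $e_i$ is current at time $e_b$ and stores the
    address of the linear cell $\cell(e_{i+1})$.  There are at most $d$ choices
    for it.
  \item For $b<i\leq a$, the write $e_i$ is current at time $e_b$ and its cell
    lies in $\fields(e_{i-1})$.  There are at most $f$ choices.
  \item For $i>a$, the write $e_i$ is one of at most $d$ writes to an
    unrestricted cell in $\fields(e_{i-1})$.  There are at most $fd$ choices.
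  \end{itemize}
  Since $fd\geq2$, the number of words of length at most $r$ is at most
  $S\sum_{k=1}^r 2^k(fd)^{k-1}\leq S\kappa^r$.

  An $r$-view of $z$ with date $e$ contains a word ending in $e$.  That word
  determines $z$, by its first letter, and $e$.  By Lemma~\ref{lm:date} it
  determines the view.
\end{proof}

\section{A Lower Bound for Polymorphic Data}
\label{sec:poly}

Our first hard input repeatedly refills a grid with new atoms and then reads it
along curves.  An imperative program keeps a list of pointers for each curve,
and these lists remain useful after every refill.  A substructural program would
need a new supply of views each time.

\begin{theorem}
  \label{thm:poly}
  A substructural machine that solves the polymorphic graph problem needs
  $\Omega(n\log n)$ steps.
\end{theorem}
\begin{proof}
  Let $q$ be a large prime.  The prologue builds a list of $q^2$ \emph{grid
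  nodes}, one for each point of $\mathbb{F}_q^2$.  For each of the $q^3$
  polynomials $\varphi$ over $\mathbb{F}_q$ of degree at most two, it builds a
  list of $q$ nodes that point to the grid nodes $(x,\varphi(x))$.  A balanced
  tree leads from the entry node to all these lists.  This takes
  $O(q^4\log q)$ commands.

  The \emph{query} for $\varphi$ walks to its list and gets the data of its $q$
  grid nodes, using $O(q)$ commands.  The input continues with $q^3$ rounds.
  Each round puts a distinct new atom in every grid node and then asks $q$
  queries.  Each query is chosen to have the greatest cost in the configuration
  reached so far.  The input has $O(q^5)$ commands.  Let $S$ be its cost, and
  put
  \[
    \rho = \left\lfloor \frac{\log q}{8\log\kappa}\right\rfloor,
    \qquad \tau = \frac{\rho q}{4}.
  \]
  Call a round \emph{cheap} if one of its queries costs at most $\tau$.  If at
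  most half of the rounds are cheap, then
  $S\geq q^4\tau/2=\Omega(q^5\log q)$.

  Suppose that more than half are cheap.  In a cheap round, let $t$ be the time
  just before a query of cost at most $\tau$.  That query had the greatest cost,
  so for \emph{every} $\varphi$ the continuation answering $\varphi$ takes at
  most $\tau$ steps.  It prints $q$ distinct atoms and therefore exposes them.
  Lemma~\ref{lm:cover} gives a set $Z$ of size at most $g+q/4<q/2$.  So three of
  these atoms are obtained from one $z\in Z$ by words shorter than $\rho$.  This
  $z$ is an address, and the three atoms are stored by writes in
  $V^\rho_t(z)$, which is a view of the actual run.

  The three atoms identify the round.  They also identify three points with
  distinct first coordinates on the graph of $\varphi$, and hence $\varphi$
  itself.  We thus obtain at least $q^6/2$ different triples, each stored within
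  one $\rho$-view.  A view stores at most $\kappa^\rho$ values, so
  \autoref{thm:count} gives
  \[
    q^6/2 \leq S\kappa^{\rho}\cdot\kappa^{3\rho} \leq S\sqrt{q}.
  \]
  Again $S=\Omega(q^5\log q)$.  For a given large $n$, Bertrand's postulate
  provides a prime $q=\Theta(n^{1/5})$ for which the input has at most $n$
  commands, and we pad it to length $n$.
\end{proof}

By \autoref{thm:upper} this bound is tight, since a machine without $\mb{set}$
is substructural.

\section{From Atoms to Bits}
\label{sec:bits}

Bits can be copied and combined, so a bit has no particular place in the heap.
We use an encoding argument instead.  If the machine can quickly answer any one
of many possible requests, then a few views determine all of the answers.  We
arrange for the answers to have been written at many different time scales.  For
some scale, very few of those views are needed, and we can compress the
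corresponding data.

For a large integer $\ell$, put
\[
  \lambda=\left\lfloor\frac{\sqrt{\ell\log\ell}}{4}\right\rfloor,\quad
  \beta=2^\lambda,\quad
  E=\left\lfloor\frac{\ell}{\lambda}\right\rfloor,\quad
  P=\left\lfloor\frac{\ell}{\log\ell}\right\rfloor,\quad
  B=\ell^2,\quad
  K=8^\ell.
\]
The number $\beta$ grows faster than every polynomial in $\ell$.  The data will
be kept in cyclic lists $A_1,\ldots,A_E$, called \emph{rings}, where $A_j$ has
$\beta^j\leq2^\ell$ nodes.  A \emph{table} assigns a node $R(i,j,b)\in A_j$ to
each \emph{row} $i\leq4^\ell$, each $j\leq E$, and each $b\leq B$.  Row $i$ is
\emph{poor} for $D\subseteq A_j$ if fewer than $B/4$ distinct nodes $R(i,j,b)$
lie outside $D$.

\begin{lemma}[Tables]
  \label{lm:table}
  For large $\ell$ there is a table such that, for every $j$ and every
  $D\subseteq A_j$ with $|D|\leq\beta^j/4$, fewer than $2^\ell$ rows are poor
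  for $D$.
\end{lemma}
\begin{proof}
  Choose the entries independently and uniformly.  Fix $j$, $D$, and a row.
  Since $B\leq\beta^j/4$, each of its $B$ entries in $A_j$ avoids $D$ and the
  earlier entries with conditional probability at least $1/2$.  By Hoeffding's
  inequality the row is poor with probability at most $\exp(-B/8)$.  Rows are
  independent, so the probability that the lemma fails is at most
  \[
    E\cdot 2^{2^\ell}\cdot\bigl(4^\ell\exp(-\ell^2/8)\bigr)^{2^\ell}<1.\qedhere
  \]
\end{proof}

Fix such a table and a machine that solves the Boolean graph problem.  The
prologue builds the rings and a list of $E$ nodes, each pointing to the
\emph{insertion position} of one ring.  For each row $i$ it builds a balanced
tree whose $EB$ leaves point to the nodes $R(i,j,b)$.  A further balanced tree
leads from the entry node to the list and to the rows.  This takes
$4^\ell\ell^{O(1)}\leq K$ commands.

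A \emph{selection} moves the second cursor from the entry node to a row $i$,
using $O(\ell)$ commands.  A subsequent \emph{probe} $(j,b)$ sends the third
cursor from there to $R(i,j,b)$ and gets its datum, using $O(\log\ell)$
commands.  A \emph{query} is a selection followed by $P$ probes, and a
\emph{partial query} is a selection followed by fewer than $P$ probes.  Either
can be specified in $O(\ell)$ bits.

The input continues with $K$ rounds.  Each round first puts one bit at the
insertion position of every ring and advances that position.  It then asks a
query of greatest cost, with ties broken in a fixed way.  The input has
$O(K\ell)$ commands and is determined by the $KE$ bits that are put.

For a round $s>K/2$ and $j\leq E$, the \emph{$j$-window} consists of the
$\beta^j$ rounds ending with $s$.  Let $H_{s,j}$ be the machine's heap at the
start of this window.  Let $X_{s,j}\in\{0,1\}^{\beta^j}$ be the data in $A_j$
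just before the query of round $s$.  A \emph{description} is a bit string that
encodes, in a fixed self-delimiting binary format, the following items:
\begin{enumerate}
\item a program counter, register contents, and a next unused address;
\item a \emph{patch}, which is a list of addresses with cell contents;
\item a list of partial queries;
\item a string of remaining bits.
\end{enumerate}
To decode it for $(s,j)$, apply the patch to $H_{s,j}$ and fill any missing
cells with constants.  Together with the first item this gives a configuration.
For each listed partial query, with row $i$, and each $b\leq B$, run the machine
from this configuration on the partial query followed by the probe $(j,b)$.
Assign the last response to the node $R(i,j,b)$.  Finally, assign the remaining
bits, in order, to the other nodes of $A_j$.  Decoding may fail or diverge, but
it has at most one result.

\begin{lemma}[Incompressibility]
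  \label{lm:incompressible}
  For large $\ell$, the bits that are put can be chosen so that no $X_{s,j}$ is
  decoded from a description of length at most $\frac78\beta^j$.
\end{lemma}
\begin{proof}
  Choose them independently and uniformly.  The heap $H_{s,j}$ depends only on
  bits put before the window.  Every node of $A_j$ receives exactly one bit
  during the window, so $X_{s,j}$ is uniform and independent of $H_{s,j}$.
  There are fewer than $2^{1+7\beta^j/8}$ short descriptions.  The probability
  that one of them yields $X_{s,j}$, for some $s$ and $j$, is therefore at most
  $KE\cdot2^{1-\beta/8}<1$.
\end{proof}

\begin{theorem}
  \label{thm:bits}
  A substructural machine that solves the Boolean graph problem needs
  $\Omega(n\sqrt{\log n/\log\log n})$ steps.
\end{theorem}
\begin{proof}
  Take the input given by Lemma~\ref{lm:incompressible}, let $S$ be its cost,
  and put
  \[
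    \rho=\left\lfloor\frac{\lambda}{8\log\kappa}\right\rfloor,\qquad
    \tau=\rho P,\qquad
    \Lambda=E\tau\kappa^{2\rho}.
  \]
  We show that $S>K\tau/8$ for large $\ell$.  This suffices, because
  $K\tau=\Omega(K\ell\sqrt{\ell/\log\ell})$.  For a given $n$ we take $\ell$
  with $K\ell=\Theta(n)$ for which the input has at most $n$ commands, and pad
  it.

  Assume instead that $S\leq K\tau/8$.  We construct a short description.  All
  views in this proof have radius $2\rho$.

  \smallskip\noindent\emph{Choosing a round.}
  At most $K/8$ rounds have a query that costs more than $\tau$.  By
  \autoref{thm:count} the run has at most $S\kappa^{2\rho}$ views, and the date
  of each lies in at most $\beta^j$ of the $j$-windows.  So for each $j$, at
  most $S\kappa^{2\rho}/\Lambda\leq K/(8E)$ of the $j$-windows contain the dates
  of more than $\beta^j\Lambda$ views.  These exceptions exclude at most $K/4$
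  rounds.  Hence there is a round $s>K/2$ whose query costs at most $\tau$ and
  whose $j$-window, for every $j$, contains the dates of at most
  $\beta^j\Lambda$ views.

  Let $t$ be the time just before the query of round $s$.  Define the \emph{age}
  of an address $z$ to be the least $j$ such that the date of $V^{2\rho}_t(z)$
  lies in the $j$-window, or $\infty$ if there is no such $j$.  Different
  addresses have different views.  Thus at most $\beta^j\Lambda$ addresses have
  age at most $j$.

  \smallskip\noindent\emph{Covering each row.}
  At time $t$ every query costs at most $\tau=\rho P$.  So each row $i$ has a
  partial query $Q_i$ after which \emph{every} probe costs at most $\rho$.
  Otherwise we could select $i$ and append $P$ probes that each cost more than
  $\rho$.  The partial query $Q_i$ costs at most $\tau$, since it can be
  completed to a query.

  Apply Lemma~\ref{lm:cover} to the continuation on $Q_i$.  There are no atoms,
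  so we obtain a set $Z_i$ of addresses with $|Z_i|\leq g+P\leq2P$.  By the
  second part of that lemma and Lemma~\ref{lm:comp}:
  \begin{quote}
    $(*)$\quad If $Q_i$ followed by one probe exposes an address $u$, then the
    write to $u$ that is current at $t$ occurs in $V^{2\rho}_t(z)$ for some
    $z\in Z_i$.
  \end{quote}

  \smallskip\noindent\emph{Choosing an age.}
  For some $j\leq E$, the average over all rows of the number of members of
  $Z_i$ of age $j$ is at most $2P/E$.  Fix this $j$, and put $N=\beta^j$ and
  $k=\lfloor4P/E\rfloor$.  For at least half of the rows, $Z_i$ has at most $k$
  members of age $j$.  Since $E\geq\ell/(2\lambda)$,
  \[
    k\lambda\leq\frac{8P\lambda^2}{\ell}\leq\frac{\ell}{2},
    \qquad\mbox{and so}\qquad \beta^k\leq2^{\ell/2}.
  \]

  \smallskip\noindent\emph{Choosing a patch.}
  Divide the addresses of age $j$ into $\beta$ classes, each of size at most
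  $\beta^{j-1}\Lambda$.  Say that a $k$-tuple of classes \emph{serves} row $i$
  if its union contains all members of $Z_i$ of age $j$.  At least half of the
  rows are served by some tuple.  So a single tuple serves at least
  $4^\ell/(2\beta^k)\geq2^\ell$ rows.  Fix that tuple.

  Let $W$ consist of the addresses in its classes and all addresses of age less
  than $j$.  Then $|W|\leq(k+1)\beta^{j-1}\Lambda$.  For every write occurring
  in the view at time $t$ of a member of $W$, the patch lists its address and
  the contents written.  Addresses are at most $S$ and take $O(\ell)$ bits.  As
  $\kappa^{4\rho}\leq\sqrt\beta$, the length of the patch is
  \[
    O(\ell\,|W|\,\kappa^{2\rho})
    \leq \ell^{O(1)}\beta^{j-1}\kappa^{4\rho}
    \leq \ell^{O(1)}N/\sqrt\beta = o(N).
  \]

  Let $i$ be a served row, let $u$ be exposed by $Q_i$ followed by one probe,
  and take $z\in Z_i$ as in $(*)$.  If $z$ has age at most $j$, then $z\in W$
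  and the patch supplies the contents of $u$ at time $t$.  If $z$ has greater
  age, then the current write to $u$ precedes the $j$-window, and $H_{s,j}$
  already has those contents.  The patch cannot spoil them, since it lists only
  writes that are current at $t$.  So the patched heap agrees with the heap of
  time $t$ at every exposed address.

  Take the first item of the description from the configuration at time $t$.
  By \autoref{thm:ft}, decoding $Q_i$ then gives the same responses as the real
  machine would.  These are the correct bits at all nodes $R(i,j,b)$.

  \smallskip\noindent\emph{Choosing the partial queries.}
  Start with $D=\emptyset$.  While $|D|\leq N/4$, choose a served row $i$ that
  is not poor for $D$, list $Q_i$, and add its nodes $R(i,j,b)$ to $D$.  Such a
  row exists by Lemma~\ref{lm:table}.  Each choice adds at least $B/4$ nodes, so
  we list at most $N/B+1$ partial queries.  They take $O(N/\ell+\ell)=o(N)$
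  bits.  The last item consists of the data outside $D$, which are fewer than
  $3N/4$ bits.

  This description decodes to $X_{s,j}$ and has length at most $3N/4+o(N)$,
  uniformly in $j$.  For large $\ell$ this contradicts
  Lemma~\ref{lm:incompressible}.
\end{proof}

\section{Lazy Programs and Kolmogorov--Uspensky Machines}
\label{sec:languages}

It remains to check that the models from the introduction are substructural.

By a \emph{lazy program} we mean a term of the call-by-need $\lambda$-calculus
with recursive bindings, constructors, and case analysis~\cite{Launchbury93}.
Its running time is the number of transitions of Sestoft's
machine~\cite{Sestoft97}.  As in~\cite{Bird97}, the program maps a lazy list of
commands to a lazy list of responses.  It is on-line if computing a response
never demands a later command.  It is polymorphic if it treats data as values of
an abstract type.

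\begin{theorem}
  A lazy on-line program for the Boolean graph problem needs
  $\Omega(n\sqrt{\log n/\log\log n})$ steps.  A polymorphic lazy on-line program
  for the graph problem needs $\Omega(n\log n)$ steps.  The same bounds hold for
  eager pure programs.
\end{theorem}
\begin{proof}
  For a fixed program, closures and environments have bounded size, and code
  pointers range over a finite set.  Keep the current environment in registers,
  each closure in a cell, and the stack in a list of immutable frames.  Each
  transition then takes a bounded number of instructions.

  A closure cell is written when it is allocated, when a recursive binding is
  tied, when it is marked as under evaluation, and when it receives its value.
  A closure that is already a value is only read; we omit any update that would
  store the same value again.  So every cell is written at most four times.

  Represent the unread input by a suspension that executes $\mb{read}$.  A
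  driver alternately forces the next command and prints the next response.
  Values of the abstract type are represented by atoms.  The resulting machine
  solves the graph problem with constant overhead.  It is substructural, with
  all cells unrestricted and $d=4$, so Theorems~\ref{thm:poly}
  and~\ref{thm:bits} apply.  Eager evaluation has the same representation,
  without updates to suspensions.
\end{proof}

A Kolmogorov--Uspensky machine stores a finitely labeled graph of bounded degree
with an active vertex.  One step inspects and rewrites the part within a fixed
distance of that vertex, and may read or print a symbol.  A storage modification
machine stores a directed graph of bounded out-degree.  In constant time it can
create a node, redirect an edge, or compare two nodes, where nodes are addressed
by fixed paths from its center.  A machine recognizes a language \emph{on-line}
if it decides each prefix before reading the next symbol.  It does so \emph{in
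real time} if the delay between symbols is bounded.

\begin{theorem}
  There is a language that a storage modification machine recognizes in real
  time, and for which every on-line Kolmogorov--Uspensky machine needs
  $\Omega(n\sqrt{\log n/\log\log n})$ steps.
\end{theorem}
\begin{proof}
  Take the Boolean command sequences whose last response is $1$.  Recognizing
  this language on-line is the same as solving the Boolean graph problem.  A
  storage modification machine does so in real time by storing the graph itself.
  Cursors are edges from the center, and a datum is an edge to one of two fixed
  nodes.

  Given a Kolmogorov--Uspensky machine, represent each vertex by a cell that
  holds its labels and the addresses of its neighbors.  Clear the cell when the
  vertex is deleted.  One step takes a bounded number of instructions.  Between
  steps, the number of cells holding a given address is at most the degree
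  bound, and within a step it can exceed that bound only by a constant.  This
  machine is substructural with all cells linear, so \autoref{thm:bits} applies.
\end{proof}

Encoding commands by binary words of a fixed length changes these bounds only by
constant factors.

\section{Related Work}

The closest earlier result is Pippenger's~\cite{Pippenger97}.  His input
specifies a permutation and then asks for it to be applied to many batches of
new atoms.  His lower bound uses the fact that, under eager evaluation, an old
cell cannot lead to a new atom.  Suspensions provide such paths, which is how
Bird, Jones, and de Moor~\cite{Bird97} avoid it.  \autoref{thm:count} allows
these paths and bounds their number.  Ben-Amram and Galil~\cite{BenAmram92}
proved a logarithmic separation between pointers and random access for
incompressible data.  The faster machine in our separation uses only pointers.
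Separations have also been studied for \emph{pointer algorithms}, whose
operations receive pointers to nodes instead of input
symbols~\cite{Cloteaux06}; Ben-Amram~\cite{BenAmram95} explains the difference
between the two settings.

With Aberl\'e, Martens, and Pfenning~\cite{AMP25} we share the unary predicate
indexed by a monoid, the use of a free monoid to track provenance, and the
treatment of unrestricted values.  Their predicate is defined on types and
determines which function a program computes.  Ours is defined on heaps and
determines what a short execution can depend on.  Its fundamental theorem is
simpler than theirs, and the lower bounds require the further counting and
encoding arguments.

Those arguments have antecedents in the theory of data structures.
\autoref{thm:count} is related to the result of Driscoll, Sarnak, Sleator, and
Tarjan~\cite{Driscoll89} that structures of bounded in-degree can be made
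partially persistent at constant amortized cost.  The count of triples in
\autoref{thm:poly} adapts Chazelle's method for range
reporting~\cite{Chazelle90}, applied here to the whole history of a heap.  In
\autoref{thm:bits}, the ages are the epochs of Fredman and
Saks~\cite{Fredman89}, and the patch is chosen by cell
sampling~\cite{Panigrahy10}.  The combination of these two methods is due to
Larsen~\cite{Larsen12}, and the use of incompressibility for on-line bounds to
Paul, Seiferas, and Simon~\cite{Paul81}.  Applied to individual cells, these
methods cannot separate our machines, since the graph problem needs only
constantly many cell accesses per command.  We apply them to views.  The second
part of Lemma~\ref{lm:cover} lets a few views supply the answers to many
alternative probes, and these answers pay for naming the partial query.

\section{Conclusion}

We have shown that on-line pointer programs lose more than a constant factor
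when cells can be freely shared or freely overwritten, but not both.  One
predicate over the free monoid of writes covers lazy evaluation, bounded
aliasing, and their combination.  For polymorphic data the loss on the graph
problem is exactly logarithmic.

For Boolean data we have placed the loss between
$\sqrt{\log n/\log\log n}$ and $\log n$, and its exact order remains open.  So
does the off-line case.  Both of our lower bounds examine queries that the
machine must be ready to answer but is never asked, and an off-line machine need
not prepare for them.

\end{document}
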